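\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ov}{\overline}
\begin{document}

\begin{center}
{\Large\bf Finite groups have almost logarithmically many conjugacy classes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\parbox{12.5cm}{\small {\sc Abstract.}
It is conjectured that a finite group of order $n$ has at least $c\log n$ conjugacy classes. We prove that it has at least $c\log n/\log\log\log n$ of them. The best previous bounds were $c\log n/\log\log n$ for solvable groups and $c_\epsilon\log n/(\log\log n)^{3+\epsilon}$ in general. We also extend Jaikin-Zapirain's superlogarithmic bound from nilpotent to supersolvable groups.}
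\end{center}

\section{Introduction}

How small can the number $k(G)$ of conjugacy classes of a finite group $G$ be, compared with $|G|$? The question goes back to Landau and is Problem 3 on Brauer's list. The standing conjecture (see Bertram's survey \cite{bertram}) is that
\[(*)\qquad k(G)\geq c\log|G|\]
for an absolute constant $c>0$. Pyber \cite{pyber} proved $k(G)\geq c\log|G|/(\log\log|G|)^8$. Keller \cite{keller} lowered the exponent 8 to 7, and to 1 for solvable groups. Baumeister, Mar\'oti and Tong-Viet \cite{bmt} then reached the exponent $3+\epsilon$ for arbitrary groups. For nilpotent groups more than $(*)$ is true: Jaikin-Zapirain \cite{jaikin} showed that $k(G)\geq c\log|G|\,\log\log|G|/\log\log\log|G|$.

Here we remove all powers of $\log\log|G|$ from the general bound.

{\bf Theorem A.} {\it There is a constant $c>0$ such that every finite group $G$ with $|G|\geq16$ satisfies}
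\[k(G)\ \geq\ c\,\frac{\log|G|}{\log\log\log|G|}.\]
(See \ref{corA} below.)

This is new even for solvable groups. It still misses $(*)$ by the triple logarithm, and we do not prove $(*)$ in general. The proof uses the Classification of Finite Simple Groups.

Theorem A is deduced from the following result, which says that $(*)$ does hold with $|G|$ replaced by the order of any elementary abelian normal section.

{\bf Theorem B.} {\it There is a constant $c>0$ such that if $M\leq N$ are normal subgroups of a finite group $G$ and $N/M$ is elementary abelian, then}
\[k(G)\ \geq\ c\log|N/M|.\]
(See \ref{corB} below.)

The arguments of \cite{pyber,keller,bmt} obtain one class from each chief factor in a nilpotent normal subgroup, which cannot give more than $\log|G|/\log\log|G|$. We instead count a class with a weight, the average order of an element of its centralizer modulo a suitable normal subgroup. This part of the strategy is modelled on Jaikin-Zapirain's work on $p$-groups \cite{jaikin}, to which we owe the use of average orders and of powerful subgroups (compare \ref{count}, \ref{central} and \ref{layers}). Outside $p$-groups there are two further obstacles: chief factors can be large, and the elements to be averaged have $p'$-parts whose fixed points may be very unevenly distributed along a chief series. Most of the paper is spent on overcoming these at the cost of a constant factor only.

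Theorems A and B are proved in Section \ref{main}. In Section \ref{appl} we establish $(*)$ when the Fitting subgroup has no very small prime divisors, sharpen the bound of \cite{jaikin} for 2-groups, and prove the next result. For supersolvable groups (where $\rho=1$) it improves the order of magnitude of Cartwright's bound $\frac35\log|G|$ \cite{cartwright}.

{\bf Theorem C.} {\it There is a constant $c>0$ such that if $|G|\geq16$ and every chief factor of $G$ inside $F(G)$ has rank at most $\rho$, where $\rho\geq1$, then}
\[k(G)\ \geq\ \frac{c}{\rho}\cdot\frac{\log|G|\,\log\log|G|}{\log\log\log|G|}.\]

Notation: Groups are finite and logarithms have base 2. The letters $c,C$ denote positive absolute constants which may change from one occurrence to the next. We write $o(x)$ for the order of $x$, and $k_{p'}(G)$ for the number of classes of $p'$-elements. As usual, $F(G)$, $F^*(G)$, $E(G)$ and $\Phi(G)$ are the Fitting subgroup, the generalized Fitting subgroup, the product of the components and the Frattini subgroup. A normal section is a quotient $N/M$ of normal subgroups of $G$, and its \emph{length} is the number of factors in a $G$-chief series of it.

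Whenever $G$ is given, $k$ denotes any number with $k\geq k(G)$ and $k\geq k_0$, where $k_0$ is a sufficiently large absolute constant, and
\[\kappa=\log k.\]
The same $k$ then serves for all quotients of $G$.

\section{Preliminaries}

We begin with the known reduction to the Fitting subgroup.

\begin{thm}\label{pk}
We have $\log|G:F(G)|\leq\kappa^8$, and $\log|W|\leq\kappa^8$ for every abelian chief factor $W$ of $G$.
\end{thm}
\begin{proof}
The proof of \cite[Corollary 3.3]{keller}, which refines \cite{pyber}, gives a nilpotent normal subgroup $N$ with $\log k(G/N)\geq c(\log|G/N|)^{1/7}$. So $\log|G:F(G)|\leq C\kappa^7$. As $F(G)$ centralizes $W$, and $G$ has at most $k$ orbits on $W$, we have $|W|\leq k|G:F(G)|$.
\end{proof}

The next two lemmas turn element orders into conjugacy classes.

\begin{lem}\label{count}
Let $N/M$ be a normal section of $G$, and let $v_1,\ldots,v_n\in N/M$ lie in distinct $G$-orbits, with stabilizers $S_1,\ldots,S_n$. If $\mathcal X$ is a union of classes of $G$, then the number of classes in $\mathcal X$ is at least
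\[\sum_{i=1}^n\frac1{|S_i|}\sum_{x\in S_i\cap\mathcal X}o(xN).\]
\end{lem}
\begin{proof}
The number of classes is $|G|^{-1}\sum_{x\in\mathcal X}|C_G(x)|$. If $\pi_i$ is the permutation character of $G$ on the orbit of $v_i$, then
\[|C_G(x)|\geq|C_{G/M}(xM)|\geq o(xN)\,|C_{N/M}(x)|\geq o(xN)\sum_i\pi_i(x).\]
Now apply Frobenius reciprocity.
\end{proof}

\begin{lem}\label{central}
Let $A$ be an abelian normal subgroup of $G$ of exponent dividing $p^{2a}$, where $a\geq1$. Then $A^{p^{2a-1}}$ has length at most $2k/p^a$.
\end{lem}
\begin{proof}
If the length is $n$, there are $u_1,\ldots,u_n\in A$ whose $p^{2a-1}$-th powers are nontrivial and pairwise nonconjugate. The elements $v_i=u_i^{p^a}$ are then pairwise nonconjugate and lie in $N=\{y\in A\mid y^{p^a}=1\}$. The element $u_iN$ has order $p^a$ and is central in $C_G(v_i)/N$. So in each coset of $\langle u_iN\rangle$ in this group, a proportion of at most $1/p$ of the elements have order not divisible by $p^a$. By \ref{count}, $k\geq np^a/2$.
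\end{proof}

We need the following facts on powerful $p$-groups; see \cite[Propositions 1.16, 2.12 and Theorem 2.7]{ddms}.

\begin{lem}\label{powerful}
(a) Let $P$ be a $p$-group, and let $Y$ be the intersection of the kernels of all homomorphisms $P\to\GL_r(p)$. If $U\unlhd P$ is generated by $r$ elements and $U\leq\Phi(Y)$, then $U$ is powerful.

(b) Let $U$ be powerful and $U_i=U^{p^i}$. Then $U_i^{p^j}=U_{i+j}$ and $[U_i,U_j]\leq U_{i+j+1}$, and the orders $|U_i:U_{i+1}|$ are nonincreasing.
\end{lem}

\begin{lem}\label{known}
(a) A permutation group of degree $t$ with no composition factor $\Alt(n)$, $n>j\geq5$, has at least $2^{ct/j}$ orbits on the power set.

(b) If a simple group $T$ of Lie type in characteristic $p$ is a section of $\GL_n(r)$ for a prime $r\neq p$, then $\log|T|\leq C(\log n)^2$.

(c) If the trace takes $n$ values on a finite irreducible subgroup $Y$ of $\GL_d(\ov\F_p)$, then $|Y|\leq n^{d^2}$.
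\end{lem}
\begin{proof}
Part (a) is \cite[Theorem 1]{bp}. In (b), by Feit and Tits \cite{ft}, either $T$ has a nontrivial projective representation of degree at most $n$ in characteristic $r$, or $T\leq\mathrm{Sp}_{2j}(2)$ with $2^j\leq n$. The bound follows from \cite{ls} in the first case and is clear in the second. Part (c) is Burnside's: some $y_1,\ldots,y_{d^2}\in Y$ span the matrix algebra, and $y$ is determined by the traces of the $yy_i$.
\end{proof}

For the rest of this section fix a prime $p$.

\begin{defn}
(a) For a finite $\F_pX$-module $W$ put
\[\nu(X,W)=\sum_w k_{p'}(C_X(w)),\]
where $w$ runs over representatives of the orbits on $W\setminus\{0\}$. This is the number of $X$-orbits on pairs $(w,s)$, where $s$ is a $p'$-element fixing $w\neq0$. It does not increase if we factor out a normal subgroup acting trivially on $W$.

(b) For $B\geq4$, a quantity is \emph{$B$-small} if it is at most $2^{(\log B)^C}$ for an absolute constant $C$. Note that if $B'$ is $B$-small, then so is every $B'$-small quantity.

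(c) $\LL$ is the class of simple groups of Lie type in characteristic $p$ of untwisted rank at most 20.
\end{defn}

There is an absolute constant $D$ such that every $T\in\LL$ is an irreducible linear group of degree at most $D$ over $\ov\F_p$ (take a nontrivial composition factor of the adjoint module). An element has the same trace as its $p'$-part, so \ref{known}(c) gives
\begin{equation}\label{lie}
|T|\leq k_{p'}(T)^{D^2}\qquad(T\in\LL).
\end{equation}

\begin{lem}\label{nu}
If $W_1,\ldots,W_m$ are the factors of a $G$-chief series of a normal $p$-subgroup of $G$, then $\sum_i\nu(G,W_i)\leq k(G)$.
\end{lem}
\begin{proof}
Let $W_i=N_i/N_{i-1}$, and let the $p'$-element $s$ fix $0\neq w\in W_i$. By coprime action $w$ has a preimage $u\in C_{N_i}(s)$. The class of $su$ determines $i$ and the orbit of $(w,s)$.
\end{proof}

So we are led to irreducible modules for which $\nu$ is very small.

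\begin{prop}\label{structure}
Let $B\geq4$ and $L=\log B$. Let $W$ be a faithful irreducible $\F_pX$-module with $\log|W|\leq B$ and $\nu(X,W)\leq B$.

(a) A $p'$-element of $X$ fixing a nonzero vector has order at most $\Omega=2^{3L^2}$.

(b) For each prime $r\neq p$, every $r$-subgroup of $X$ is generated by at most $L^C$ elements.

(c) There are normal subgroups $A\leq R$ of $X$ such that $|X:R|$ is $B$-small, $A$ is a central $p'$-subgroup of $R$, and $R/A$ is a direct product of at most $L^C$ members of $\LL$.
\end{prop}
\begin{proof}
(a) The powers of such an element $s$ lie in at most $B$ classes. So $o(s)$ has at most $B$ divisors, and hence at most $L$ prime divisors. Let $y$ be a power of $s$ of prime power order $e$. It has an eigenvalue $\zeta$ of order $e$, and if $y^j$ is conjugate to $y$, then $\zeta^j$ is an eigenvalue of $y$. Thus a class contains at most $\dim W\leq B$ generators of $\langle y\rangle$, and $e\leq2B^2$. Hence $o(s)\leq(2B^2)^L\leq\Omega$.

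For (b) and (c), write $W=W_1\oplus\cdots\oplus W_t$ with the summands permuted transitively by $X$ and $t$ maximal. The group $X_1$ induced on $W_1$ by $N_X(W_1)$ is primitive, and it inherits (a) since $p'$-elements lift to $p'$-elements. We shall use that $\Alt(n)$, $n\geq5$, has a $p'$-element of order at least $2^{c\sqrt n}$; for large $n$ take one cycle of each odd prime length $r\leq\sqrt n$, $r\neq p$.

{\it The generalized Fitting subgroup.} Normal subgroups of $X_1$ act homogeneously on $W_1$. Let $Z$ be a maximal abelian normal subgroup of $X_1$ and $Y=C_{X_1}(Z)$. Then $Z$ spans a field, so it is a cyclic $p'$-group and $|X_1:Y|\leq B$. Every abelian characteristic subgroup of $Y$ lies in $Z$. Hence $F=F(Y)$ has centre $Z$ and class at most 2, and $C_Y(F^*(Y))=Z$. By homogeneity $F^*(Y)$ has a faithful irreducible module of dimension at most $B$ over $\ov\F_p$. This is a tensor product of irreducible modules for the $p'$-group $F$ and for the components of $Y$. So there are at most $L$ components, and $|F:Z|\leq B^2$. The number of automorphisms of $F$ fixing $Z$ pointwise is at most $|\Aut(F/Z)|\,|\mathrm{Hom}(F/Z,Z)|\leq B^{4L+2}$. Moreover $C_Y(F)/Z$ embeds in $\Aut(E(Y))$, and each simple factor $T$ of $E(Y)$ has $|\Out(T)|\leq C\log|T|\leq CB^2$. Therefore $|X_1:ZE(Y)|$ is $B$-small.

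{\it The components.} Let $\Lambda$ be a component of $Y$ with $T=\Lambda/Z(\Lambda)\notin\LL$, and put $z=|Z(\Lambda)|$. We claim that $|T|$ is $B$-small. By \ref{known}(b) we may assume that $T$ is alternating of degree at least 10, or classical in characteristic $p$ of rank greater than 20.

Suppose that two commuting $p'$-elements of $T$ generate a group mapping onto $C_a\times C_a$, and lift them to $p'$-elements $x,y\in\Lambda$. Then $\langle x^z,y^z\rangle$ is an abelian $p'$-group mapping onto $C_{a'}\times C_{a'}$ with $a'\geq a/z$. Its kernel on an irreducible submodule of $W_1$ has cyclic quotient, so it contains an element of order at least $\sqrt{a'}$. By (a),
\[a\leq z\Omega^2.\]
If $T=\Alt(n)$, the subgroup $\Alt(\lfloor n/2\rfloor)^2$ allows $a\geq2^{c\sqrt n}$, while $z\leq2$. So $n\leq CL^4$. If $T$ is classical of rank $b>20$ over $\F_q$, it contains a central quotient of $\SL_j(q)\times\SL_j(q)$ with $j=\lfloor b/5\rfloor$. Singer cycles allow $a\geq q^{j-2}$, while $z\leq b+1$. So $b\log q\leq CL^2$ and $\log|T|\leq CL^4$. This proves the claim.

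Let $R_1$ be the product of $Z$ and the components of $Y$ whose simple quotients lie in $\LL$. We have shown that $X_1$ satisfies (c) with the subgroups $Z\leq R_1$. It also satisfies (b), because $r$-subgroups of $\GL_D(\ov\F_p)$ are monomial and so have a bounded number of generators.

{\it The number of summands.} Suppose that $\Alt(n)$ is a section of $X$. Put $u=\lfloor L\rfloor+1$ and $j=\lfloor n/u\rfloor$, and assume $j\geq5$. Then $\Alt(j)^u$ is a section of $X$. As $|X:N_X(W_1)|=t\leq B<2^u$, the group $N_X(W_1)$ covers one of the $u$ factors of a composition series of this section. So $\Alt(j)$ is a section of $C_X(W_1)$ or of $X_1$. In the first case $2^{c\sqrt j}\leq\Omega$ by (a). In the second, (b) for $X_1$ and $r\in\{3,5\}\setminus\{p\}$ gives $j\leq L^C$. So in any case $n\leq L^C$. Considering supports of vectors, we see that $X$ has at most $B+1$ orbits on the subsets of $\{W_1,\ldots,W_t\}$. Now \ref{known}(a) yields $t\leq L^C$.

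Since $X$ embeds in $X_1\wr S_t$, (b) follows. Transport $Z\leq R_1$ to groups $Z_i\leq R_i$ acting on $W_i$. Let $R$, respectively $A$, consist of the elements of $X$ that stabilize every $W_i$ and induce on it an element of $R_i$, respectively $Z_i$. These subgroups are normal in $X$, $A$ is a central $p'$-subgroup of $R$, and $|X:R|\leq t!\,|X_1:R_1|^t$. Each projection of $R/A$ to $R_i/Z_i$ is a normal subgroup. So $R/A$ is a subdirect product of at most $tL$ members of $\LL$, and hence is isomorphic to the direct product of some of them.
\end{proof}

\begin{lem}\label{conseq}
Keep the hypotheses of \ref{structure}.

(a) $\log|W|\leq C\log k(X)+L^C$.

(b) If $0\neq w\in W$ and $S=C_X(w)$, then $|S:O_p(S)|$ is $B$-small.

(c) If $Y\unlhd X$ contains at most $B$ classes of $p'$-elements of $X$, then $|Y|$ is $B$-small.

(d) The number of classes of $p'$-elements of $X$ of order at most $B$ is $B$-small.
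\end{lem}
\begin{proof}
(a) We have $|W|\leq1+B|X|$ and $k(R)\leq|X:R|\,k(X)$. Also $|A|\leq k(R)$, and $|R/A|\leq k(R)^{D^2}$ by (\ref{lie}).

(b) By \ref{structure}(a),(b), the abelian group $S\cap A$ has $B$-small order. Let $S_T\leq\GL_D(\ov\F_p)$ be the projection of $S\cap R$ to a simple factor $T$ of $R/A$. The eigenvalues of its elements have order at most $\Omega$, so on each composition factor of the module the trace takes at most $\Omega^{2D}$ values. By \ref{known}(c), $|S_T:O_p(S_T)|\leq\Omega^{2D^3}$. The elements of $S\cap R$ projecting into $O_p(S_T)$ for all $T$ therefore form a subnormal subgroup of $S$ of $B$-small index. It is the direct product of $S\cap A$ and a $p$-group, and that $p$-group lies in $O_p(S)$.

(c) The $p'$-elements of $Y\cap R$ form at most $B'=B|X:R|$ classes of $R$. So $|Y\cap A|\leq B'$, and $(Y\cap R)A/A$, being a product of simple factors of $R/A$, has order at most $(B')^{D^2}$ by (\ref{lie}).

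(d) Let $\rho=L^C$ be as in \ref{structure}(b), let $e$ be a power of a prime $r\neq p$, and let $Q$ be an $r$-subgroup of $X$. As $\log|Q|\leq B^2$, its derived length is at most $2L+1$. Suppose that $M\unlhd Q$ is abelian and $y^e=1$. The solutions of $x^e=1$ in $yM$ form $|H^1(C_e,M)|\leq e^\rho$ orbits under $M$. Applying this to the quotients of $Q$ by the terms of its derived series, we find that the solutions in $Q$ form at most $e^{\rho(2L+1)}$ classes. By Sylow's theorem the same bound holds in every subgroup of $X$. For an arbitrary $p'$-number $n$, choose the primary parts of a solution of $x^n=1$ one at a time, each in the centralizer of the previous ones. This gives at most $n^{\rho(2L+1)}$ classes. Now sum over $n\leq B$.
\end{proof}

Finally we extend \ref{conseq}(d) to modules that are not faithful.

\begin{lem}\label{kernel}
Let $B\geq4$, and let $H$ be a group with $O_p(H)=1$ and $\log|H|\leq B$. Let $W$ be an irreducible $\F_pH$-module with $\log|W|\leq B$ and $\nu(H,W)\leq B$, and put $K=C_H(W)$. Then the $p'$-elements $s\in H$ with $o(sK)\leq B$ form a $B$-small number of classes.
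\end{lem}
\begin{proof}
Apply \ref{structure} to $X=H/K$. Let $E$ be the product of the components of $H$ not contained in $K$. It centralizes $K$, and its image $\ov E$ in $X$ equals that of $E(H)$.

The group $H/E(H)C_H(E(H))$ embeds in $\Out(E(H))$, and $C_H(E(H))$ acts on $F(H)$ with abelian kernel. By Schreier's conjecture, and since $F(H)$ is a $p'$-group, every nonabelian composition factor of $H/E(H)$ is thus a section of $S_n$ or of $\GL_n(r)$, for some $n\leq B$ and some prime $r\neq p$. By \ref{known}(b), those which lie in $\LL$ have $B$-small order. This applies to the at most $(\log B)^C$ simple factors of $R\ov E/A\ov E$. Hence $|X:A\ov E|$ is $B$-small.

Let $0\neq w\in W$ and $S=C_X(w)$. Then $S$ has at most $B$ orbits on the $p'$-classes of $K$, and $S\cap\ov E$ fixes all these classes. Since $A\ov E/\ov E$ is a $p'$-group, $S\cap\ov E$ contains $O_p(S)\cap A\ov E$, which has $B$-small index in $S$ by \ref{conseq}(b). So $k_{p'}(K)$ is $B$-small.

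The number of $p'$-classes of $H$ mapping to the class of $sK$ is at most $k_{p'}(\langle s\rangle K)$. This is at most $o(sK)\,k_{p'}(K)$, by Clifford's theorem for Brauer characters. Now use \ref{conseq}(d).
\end{proof}

\section{The main results}\label{main}

All our general bounds come from the following theorem.

\begin{thm}\label{key}
Let $V$ be a normal section of $G$ which is an elementary abelian $p$-group of length $m$. If $\log|V|\geq k/\kappa$, then
\[\log|V|\leq C\kappa m\qquad\mbox{and}\qquad m\leq C\,\frac{k}{\kappa}\cdot\frac{\log p}{p}.\]
\end{thm}
\begin{proof}
In this proof ``small'' means $\kappa$-small. As $k$ is large, each small quantity that occurs is less than $k^{1/10}$.

Passing to a quotient, we may assume that $V\unlhd G$. Write $V$ additively, and let $0=V_0<V_1<\cdots<V_m=V$ be a $G$-chief series. Put $W_i=V_i/V_{i-1}$ and $K_i=C_G(W_i)$. Fix $v_i\in V_i\setminus V_{i-1}$, and for $0\leq b<i$ let
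\[S_{b,i}=C_G(v_i+V_b),\qquad S_i=S_{i-1,i}.\]
Thus $S_{0,i}\leq S_{1,i}\leq\cdots\leq S_i$. By \ref{pk}, $k/\kappa^9\leq m\leq k$. If $Q=O_{p'}(F(G))$ has length $m'$, then $V\times Q$ contains at least $mm'$ classes of $G$, so $m'\leq\kappa^9$. By \ref{pk} again, $H=G/O_p(G)$ satisfies $\log|H|\leq\kappa^{18}$.

\medskip
{\it Step 1: Most factors have few orbits.} Put $B_1=\kappa^{30}$ and
\[I=\{i\mid\nu(G,W_i)\leq B_1\}.\]
By \ref{nu}, at most $k/\kappa^{30}\leq m/\kappa^{21}$ indices lie outside $I$, and together they contribute at most $m$ to $\log|V|$. For $i\in I$ we have $\log|W_i|\leq C\kappa$ by \ref{conseq}(a). This proves the first assertion.

\medskip
{\it Step 2: Few $p'$-elements have fixed points on these factors.} If $i\in I$, then $K_i\leq S_i$ contains at most $B_1$ classes of $p'$-elements of $G$. Fix $i_0\in I$. By \ref{conseq}(c), $|K_iK_{i_0}/K_{i_0}|$ is small for all $i\in I$. Together with \ref{structure}(a), this shows that a $p'$-element fixing a nonzero vector of some $W_i$, $i\in I$, has small order modulo $K_{i_0}$. Apply \ref{kernel} to $H$ and $W_{i_0}$, with a small $B\geq B_1$ exceeding these orders. We get a small number $B_2\geq1$ such that at most $B_2$ classes of $p'$-elements of $H$ have a nonzero fixed vector in some $W_i$, $i\in I$.

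Now put
\[J=\{j\mid\nu(G,W_j)\leq B_1B_2\}\supseteq I,\qquad \ov G=G\Big/\bigcap_{j\in J}K_j.\]
Then $\ov G$ is a quotient of $H$, and $O_p(\ov G)=1$. The \emph{type} of $x\in G$ is the $\ov G$-class of the $p'$-part of $\ov x$. For a type $\sigma$ and $s\in\sigma$ define
\[a_\sigma(j)=\begin{cases}\dim C_{W_j}(s)&(j\in J),\\0&(j\notin J),\end{cases}
\qquad g(j)=\begin{cases}0&(j\in J),\\ \dim W_j&(j\notin J).\end{cases}\]
Write $a_\sigma(b,i)=\sum_{b<j\leq i}a_\sigma(j)$, define $g(b,i)$ likewise, and put $d_\sigma=a_\sigma(0,m)$. At most $B_2$ types have $a_\sigma(i)>0$ for some $i\in I$. Also, by \ref{nu} and \ref{pk},
\begin{equation}\label{gtotal}
g(0,m)\leq\frac{\kappa^8k}{B_1B_2}\leq\frac{m}{100B_2}.
\end{equation}

\medskip
{\it Step 3: There is an integer $h\leq(\log\kappa)^C$ with $|\ov S_i:O_p(\ov S_i)|\leq2^h$ for all $i\in I$.} Let $M$ be the product of the minimal normal subgroups of $\ov G$ contained in $\ov K_i$. It is the direct product of $u$ of them, say. None of these is a $p$-group, so $2^u\leq B_1$. Since $M$ has length $u$, there are at most $u$ indices $j\in J$ such that the intersection of the corresponding $\ov K_j$ meets $M$ trivially. It then meets $\ov K_i$ trivially. By \ref{conseq}(c) with $B=B_1B_2$, the image of $K_i$ in each $G/K_j$ has small order. Hence $|\ov K_i|$ is small, and so is $|\Aut(\ov K_i)|$.

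Let $Y/\ov K_i=O_p(\ov S_i/\ov K_i)$. By \ref{conseq}(b), $Y$ has small index in $\ov S_i$, and so has $C_Y(\ov K_i)$. The latter is a central extension of a subgroup of $\ov K_i$ by a $p$-group. So its Sylow $p$-subgroup is normal in $\ov S_i$ and has small index, as required.

For $i\in I$ let $\mu_{b,i}(\sigma)$ be the proportion of elements of $S_{b,i}$ of type $\sigma$. It can be nonzero only if $a_\sigma(i)>0$. By the Schur--Zassenhaus theorem, two $p'$-elements in the same coset of $O_p(\ov S_i)$ in $\ov S_i$ are conjugate. So $\mu_{b,i}$ depends only on the image of $S_{b,i}$ in $\ov S_i/O_p(\ov S_i)$, and these images form a chain. Consequently:
\begin{equation}\label{stable}
\parbox{11cm}{Every nonzero value of $\mu_{b,i}$ is at least $2^{-h}$, and for fixed $i$ the distribution $\mu_{b,i}$ changes at most $h$ times as $b$ runs from $0$ to $i-1$.}
\end{equation}

\medskip
{\it Step 4: Orders of elements in stabilizers.} Let $i\in I$ and $b<i$, and call $x\in G$ exceptional if $|C_V(x)|>k^2|C_{V_i/V_b}(x)|$. Let $\pi$ be the permutation character on the orbit of $v_i+V_b$. The proportion of exceptional elements in $S_{b,i}$ is
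\[\frac1{|G|}\sum_{x\ \mathrm{exceptional}}\pi(x)\ \leq\ \frac1{k^2|G|}\sum_{x\in G}|C_V(x)|\ \leq\ \frac1k\ \leq\ 2^{-h-1},\]
because $G$ has at most $k$ orbits on $V$. By (\ref{stable}), the nonexceptional elements of type $\sigma$ thus make up a proportion of at least $\mu_{b,i}(\sigma)/2$ of $S_{b,i}$.

Let $x$ be such an element, with $p'$-part $s$ and $p$-part $y$. By coprime action,
\[\dim C_V(s)\geq d_\sigma\quad\mbox{and}\quad\dim C_V(x)\leq2\kappa+a_\sigma(b,i)+g(b,i).\]
The number of Jordan blocks of $y$ on $C_V(s)$ is $\dim C_V(x)$, and each has size at most $o(yV)$. Hence
\begin{equation}\label{order}
\mbox{the $p$-part of $o(xV)$ is at least }\ \frac{d_\sigma}{2\kappa+a_\sigma(b,i)+g(b,i)}.
\end{equation}

As a first consequence, $p$ is small. Indeed, take $b=0$ and the trivial type, for which $d_\sigma\geq|J|\geq m/2$ and $\mu_{0,i}(\sigma)\geq2^{-h}$. There are at least $k/\kappa^{19}$ indices $i\in I$ with $i\leq m/\kappa^9$. For these the denominator in (\ref{order}) is at most $2\kappa+m/\kappa<d_\sigma$, so $o(xV)\geq p$. Now \ref{count} gives $k\geq(k/\kappa^{19})\,2^{-h-1}p$, that is, $p\leq2^{h+1}\kappa^{19}$.

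\medskip
{\it Step 5: Regular indices.} Put $\theta=1/(10B_2)$. Call $i\in I$ \emph{regular} if $i>m/2$ and, for all $0\leq b<i$ and all $\sigma$ with $a_\sigma(i)>0$,
\begin{equation}\label{regular}
g(b,i)\ \leq\ \theta(i-b)\ \leq\ a_\sigma(b,i).
\end{equation}
We claim that at least $m/5$ indices are regular. If to each $i$ in some set of indices we attach an interval $(b_i,i]$, then the set is covered by a disjoint subfamily of these intervals: repeatedly take the interval of the largest index not yet covered.

Apply this to the indices for which the left inequality in (\ref{regular}) fails for some $b$. The disjoint intervals have total length at most $g(0,m)/\theta$, which is at most $m/10$ by (\ref{gtotal}). Next fix $\sigma$, and apply it to the indices with $a_\sigma(i)\geq1$ for which the right inequality fails for some $b$. Their number is at most the sum of $a_\sigma$ over the disjoint intervals, hence at most $\theta m$. At most $B_2$ types matter, so these exclude at most $m/10$ indices in all. Finally, at most $m/10$ indices lie outside $I$. The claim follows.

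\medskip
{\it Step 6: Summation.} Put $n_0=\lceil\sqrt m\,\rceil$ and $n_1=\lfloor m/2\rfloor$, so that $\theta n_0\geq2\kappa$ and $\log(n_1/n_0)\geq\kappa/3$. From now on we consider only types with $d_\sigma>0$. For $t>0$ let $\varphi_\sigma(t)$ be the least of the numbers $1,p,p^2,\ldots$ which is at least $d_\sigma/(3t)$. This function is nonincreasing, and its integral over each interval $[d_\sigma/(3p^j),\,d_\sigma/(3p^{j-1})]$, $j\geq1$, is $(p-1)d_\sigma/3$. Counting such intervals inside $[t',t''/3]$, we get
\begin{equation}\label{integral}
\frac1{d_\sigma}\int_{t'}^{t''}\varphi_\sigma(t)\,dt\ \geq\ \frac{p-1}{3\log p}\,\log\frac{t''}{3p^2t'}\qquad(0<t'\leq t''\leq d_\sigma).
\end{equation}

Let $k_\sigma$ be the number of classes of $G$ of type $\sigma$. If $i$ is regular, $i-b\geq n_0$ and $\mu_{b,i}(\sigma)>0$, then by (\ref{regular}) the denominator in (\ref{order}) is at most $3a_\sigma(b,i)$. Thus \ref{count}, applied to $V/V_b$, shows for every $b$ and $\sigma$ that
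\[k_\sigma\ \geq\ \frac12\sum_{\substack{i\ \mathrm{regular}\\ n_0\leq i-b<n_1}}\mu_{b,i}(\sigma)\,\varphi_\sigma(a_\sigma(b,i)),\]
where terms with $\mu_{b,i}(\sigma)=0$ are omitted. The point is that we may average over $b$ differently for each $\sigma$. We use the weights $a_\sigma(b)/d_\sigma$, $1\leq b\leq m$, and then sum over $\sigma$. This gives $k\geq\frac12\sum_{i\ \mathrm{regular}}\Sigma_i$, where
\[\Sigma_i=\sum_{n_0\leq n<n_1}\ \sum_\sigma\mu_{i-n,i}(\sigma)\,\frac{a_\sigma(i-n)}{d_\sigma}\,\varphi_\sigma(a_\sigma(i-n,i)).\]

Fix a regular $i$. By (\ref{stable}), $[n_0,n_1)$ splits into at most $h+1$ intervals $[n',n'')$ with integer endpoints, on each of which $\mu_{i-n,i}$ is a fixed probability distribution $\mu$. Consider one of them and a type with $\mu(\sigma)>0$, and put
\[t'=a_\sigma(i-n',i)\leq\kappa^8n',\qquad t''=a_\sigma(i-n'',i)\geq\theta n''.\]
Since $a_\sigma(i-n)=a_\sigma(i-n-1,i)-a_\sigma(i-n,i)$ and $\varphi_\sigma$ is nonincreasing, (\ref{integral}) yields
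\begin{align*}
\sum_{n'\leq n<n''}\frac{a_\sigma(i-n)}{d_\sigma}\,\varphi_\sigma(a_\sigma(i-n,i))
&\geq\frac1{d_\sigma}\int_{t'}^{t''}\varphi_\sigma(t)\,dt\\
&\geq\frac{p-1}{3\log p}\left(\log\frac{n''}{n'}-\log\frac{3p^2\kappa^8}{\theta}\right).
\end{align*}
The last expression does not depend on $\sigma$. Averaging with respect to $\mu$ and adding over the intervals, we obtain
\[\Sigma_i\ \geq\ \frac{p-1}{3\log p}\left(\frac\kappa3-(h+1)\log\frac{3p^2\kappa^8}{\theta}\right)\ \geq\ \frac{(p-1)\kappa}{12\log p},\]
because $p$ and $1/\theta$ are small, so that the subtracted term is at most $(\log\kappa)^C$. By Step 5,
\[k\ \geq\ \frac{(p-1)\,\kappa m}{120\log p},\]
which is the second assertion.
\end{proof}

Taking $k=\max\{k(G),k_0\}\leq k_0k(G)$ in the next statement gives Theorem B.

\begin{cor}\label{corB}
If a normal section $V$ of $G$ is an elementary abelian $p$-group, then
\[\log|V|\leq Ck\left(\frac1\kappa+\frac{\log p}{p}\right).\]
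In particular, $\log|V|\leq Ck$.
\end{cor}
\begin{proof}
Either $\log|V|<k/\kappa$, or the two inequalities of \ref{key} apply.
\end{proof}

It remains to see that very few such sections account for almost all of $G$.

\begin{prop}\label{layers}
There are a prime $p$ and normal sections $V^{(1)},\ldots,V^{(n)}$ of $G$ inside $F(G)$, all of them elementary abelian $p$-groups, such that $n\leq C\log\kappa$ and
\[\log|G|\ \leq\ \frac k\kappa+\sum_{j=1}^n\log|V^{(j)}|.\]
\end{prop}
\begin{proof}
By \ref{pk} we may assume that $F(G)\neq1$. Let $m_r$ be the length of $O_r(G)$, and choose $p$ with $m_p$ maximal. Counting classes in $F(G)$ gives $\prod_r(m_r+1)\leq k$. So at most $\kappa$ of the $m_r$ are nonzero, and $m_r\leq\sqrt k$ for $r\neq p$. By \ref{pk}, $Q=O_{p'}(F(G))$ has $\log|Q|\leq\kappa^9\sqrt k$. Put $G_1=G/Q$ and $P=F(G)/Q$. Then $\log|G_1:P|\leq\kappa^8$ and $\log|P|\leq k\kappa^8$.

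Let $\Delta$ be the augmentation ideal of $\F_pP$, and put $P_j=\{x\in P\mid x-1\in\Delta^{2^j}\}$. These subgroups are normal in $G_1$, $P_0=P$, and $P_j/P_{j+1}$ is elementary abelian. As $G_1/P_j$ has at most $k$ orbits on $P_j/P_{j+1}$, we have $k|G_1:P_{j+1}|\leq(k|G_1:P_j|)^2$. Hence $\log|G_1:P_j|\leq2^{j+1}\kappa^8$. For $j_0=\lfloor\kappa-10\log\kappa\rfloor$ this gives
\[\log|G_1:P_{j_0}|\leq2k/\kappa^2.\]

Let $j_1=\lceil\kappa+8\log\kappa\rceil$ and $r=2^{j_1}\geq\log|P|$. The ideal $\Delta^r$ annihilates every $\F_pP$-module of dimension $r$, so $P_{j_1}$ lies in the kernel of every homomorphism $P\to\GL_r(p)$. By \ref{powerful}(a), $U=\Phi(P_{j_1})$ is powerful. Put $U_i=U^{p^i}$. By \ref{powerful}(b) we can apply \ref{central} to the subgroup $U_{2a}/U_{4a}$ of $G_1/U_{4a}$, for any $a\geq1$. With \ref{pk} we obtain
\[\log|U_{4a}:U_{4a+4}|\leq4\log|U_{4a-1}:U_{4a}|\leq8k\kappa^8\,2^{-a}.\]
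Summing over $a\geq a_0=\lceil10\log\kappa\rceil$ gives $\log|U_{4a_0}|\leq16k/\kappa^2$.

Now take the sections $P_j/P_{j+1}$ for $j_0\leq j<j_1$, the section $P_{j_1}/U$, and the sections $U_i/U_{i+1}$ for $0\leq i<4a_0$. There are at most $C\log\kappa$ of them, and the rest of $G$ contributes at most $\kappa^9\sqrt k+18k/\kappa^2\leq k/\kappa$ to $\log|G|$.
\end{proof}

\begin{cor}\label{corA}
We have $\log|G|\leq Ck\log\log k$. Consequently, if $|G|\geq16$, then
\[k(G)\geq c\,\frac{\log|G|}{\log\log\log|G|}.\]
\end{cor}
\begin{proof}
The first assertion follows from \ref{corB} and \ref{layers}. For the second take $k=\max\{k(G),k_0\}$. If $k\geq\log|G|$ there is nothing to prove, and otherwise $\log\log k\leq\log\log\log|G|$.
\end{proof}

\section{More applications}\label{appl}

Throughout this section $k=\max\{k(G),k_0\}$. When the chief factors have small rank, the bound on $m$ in \ref{key} gives more than $(*)$. The following is Theorem C.

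\begin{thm}
Suppose that $|G|\geq16$ and that all chief factors of $G$ inside $F(G)$ have rank at most $\rho$, where $\rho\geq1$. Then
\[k(G)\geq\frac c\rho\cdot\frac{\log|G|\,\log\log|G|}{\log\log\log|G|}.\]
\end{thm}
\begin{proof}
Let $V$ be one of the sections in \ref{layers}, of length $m$. Either $\log|V|<k/\kappa$, or \ref{key} gives $\log|V|\leq\rho m\log p\leq C\rho k/\kappa$. Hence $\log|G|\leq C\rho k(\log\kappa)/\kappa$. Since $\kappa\geq c\log\log|G|$ by \ref{corA}, the assertion follows.
\end{proof}

Next we show that only very small primes can obstruct $(*)$.

\begin{cor}
If $|G|\geq16$ and every prime divisor of $|F(G)|$ is at least $(\log\log\log|G|)^2$, then $k(G)\geq c\log|G|$.
\end{cor}
\begin{proof}
We may assume that $k\leq\log|G|$. If any section in \ref{layers} is nontrivial, then $p\geq(\log\kappa)^2$, so $(\log p)/p\leq2/\log\kappa$. By \ref{corB}, each section $V$ has $\log|V|\leq Ck/\log\kappa$. Hence $\log|G|\leq Ck$.
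\end{proof}

Finally, for 2-groups the triple logarithm can be removed from the bound in \cite{jaikin}. Here the Jordan blocks used for (\ref{order}) are replaced by a count of square roots in the manner of Brauer and Fowler.

\begin{thm}
If $G$ is a 2-group of order at least 4, then
\[k(G)\geq c\log|G|\,\log\log|G|.\]
\end{thm}
\begin{proof}
Let $X$ be a quotient of $G$, and let $r(y)$ be the number of square roots of $y\in X$. By the Frobenius--Schur formula, $\sum_yr(y)^2\leq k|X|$. Now $r(x^2)\geq|C_X(x^2):C_X(x)|$, so summing over the class of $x^2$ alone gives $k|C_X(x^2)|\leq(k|C_X(x)|)^2$. Iterating, we get
\begin{equation}\label{bf}
|X|\leq(k|C_X(x)|)^{o(x)}\qquad(x\in X).
\end{equation}
Let $|G|=2^n$. We may assume that $n$ is large and $k\leq n^2$. Take a chief series $1=N_0<\cdots<N_n=G$, put $N=N_{\lfloor n/2\rfloor}$, and choose $v_i\in N_i\setminus N_{i-1}$ for $1\leq i\leq n/2$. The average of $|C_G(x)|$ over $G$ is at most $k$, and $|G:C_G(v_i)|\leq2^i$. So at least half of the $x\in C_G(v_i)$ satisfy $|C_G(x)|\leq2^{i+1}k$. For these, (\ref{bf}) with $X=G/N$ gives $o(xN)\geq n/(2(i+1+2\kappa))$. By \ref{count},
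\[k\geq\frac n4\sum_{1\leq i\leq n/2}\frac1{i+1+2\kappa}\geq cn\log n.\qedhere\]
\end{proof}

\end{document}
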